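\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[utf8]{inputenc}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Int}{int}

\title{Tangencies and Bifurcation Values of Polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which tangency values at infinity of a polynomial $f\colon\R^n\to\R$ are bifurcation values, that is, levels at which $f$ is not a locally trivial fibration. To a regular value $\lambda$ we attach two cobordisms, cut out on a large sphere by the inequalities $0\le\pm(f-\lambda)\le\eps$, and we prove the following.
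\begin{itemize}
\item For $n\ne5$, the polynomial is a trivial fibration near $\lambda$ if and only if both are $h$-cobordisms. A variant of this criterion holds for every $n$, and also for complex polynomials.
\item For $n\le4$, the bifurcation set can be computed from the coefficients of $f$.
\item For each $n\ge6$, deciding whether $0$ is a bifurcation value is equivalent to the halting problem.
\end{itemize}
For $n\ge6$ it is also undecidable whether the sublevel sets of a polynomial bounded from below change their topological type at a given regular value.
\end{abstract}

\maketitle

\section{Introduction}

Let $f\colon\R^n\to\R$ be a polynomial. Behind the optimization problem
\begin{equation}
\text{minimize } f(x)\quad\text{over } x\in\R^n \tag{P}
\end{equation}
stand the families of level sets $F_t:=f^{-1}(t)$ and sublevel sets $\mathscr L(t):=\{f\le t\}$. Ph\d{a}m \cite{Pham} showed that the \emph{tangency variety}
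$$\Gamma:=\{x\in\R^n \mid \nabla f(x)\text{ and }x\text{ are linearly dependent}\}$$
governs two events in these families: the appearance of the sublevel sets, and their loss of compactness.

Both events are bifurcations. A number $\lambda$ is called \emph{typical} if, for some open interval $I\ni\lambda$, there is a diffeomorphism $F_\lambda\times I\to f^{-1}(I)$ that turns $f$ into the projection onto $I$. The other numbers form the \emph{bifurcation set} $B(f)$. It is known (see \cite{LZ,Tibar}) that
$$K_0(f)\ \subset\ B(f)\ \subset\ K_0(f)\cup T_\infty(f),$$
where $K_0(f)$ is the set of critical values and $T_\infty(f)$ is the finite set of \emph{tangency values at infinity}, the limits of $f$ along unbounded sequences in $\Gamma$. Both inclusions can be strict. We address three questions.
\begin{enumerate}
\item Which tangency values at infinity are bifurcation values?
\item Can $B(f)$ be computed from the coefficients of $f$?
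\item Can one decide whether the sublevel sets change their topological type at a given level?
\end{enumerate}

The finiteness of $B(f)$ goes back to Thom \cite{Thom}, and its determination is a central problem in the study of singularities at infinity; see \cite{Broughton} and the monograph \cite{Tibar}. Regularity conditions at infinity give computable finite sets containing $B(f)$, such as those built from tangency values \cite{NZ,LZ} or from asymptotic critical values \cite{KOS,JK}.

Exact descriptions are known in low dimension. For complex polynomials in two variables there is the Euler characteristic criterion of Suzuki and of H\`a and L\^e \cite{HL}, which has been extended to polynomials with isolated singularities at infinity (see \cite{Tibar}). Real polynomials in two variables were treated by Tib\u ar and Zaharia \cite{TZ} and by Coste and de la Puente \cite{CP}; see \cite{DJT} for an algorithm. Ishikawa and Nguyen \cite{IN} obtained a criterion in three real variables. To our knowledge, no exact criterion covering all real polynomials in four or more variables was available, and it was not known whether an algorithm exists.

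In this paper we answer the first question in every dimension, for real and for complex polynomials (Theorems~\ref{thm:real} and~\ref{thm:complex}). For real polynomials, the answer to the second question is yes if $n\le4$ (Theorem~\ref{thm:low}), and the answers to the second and third questions are no if $n\ge6$ (Theorem~\ref{thm:high}). In contrast, boundedness, attainment and coercivity in (P) are decidable, although the last two are NP-hard \cite{AZ}. We do not settle whether $B(f)$ is computable in five real variables, or for complex polynomials.

Several ideas come from earlier work. Cobordisms between links were used to study isolated critical points by L\^e and Ramanujam \cite{LR} and by King \cite{King}. Trivializing a submersion by exhausting it with compact tubes is a method of Palmeira \cite{Palmeira} and Meigniez \cite{Meigniez}. Our source of undecidability is the group-theoretic step in Novikov's proof that spheres of dimension at least five cannot be recognized \cite{VKF,CL}; Nabutovsky \cite{Nabutovsky} applied Novikov's theorem to real algebraic hypersurfaces. Here the undecidable topology has to occur between nearby fibres of a single polynomial on $\R^n$, and all of it has to escape to infinity at one regular value. Lemmas~\ref{lem:model} and~\ref{lem:realize} achieve this.

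Section~\ref{sec:2} relates local triviality to the tangency variety. Section~\ref{sec:3} contains the main theorems, and Section~\ref{sec:4} illustrates them.

\section{Local triviality and tangencies}\label{sec:2}

\subsection{Preliminaries}

We write $\B_r$ for the closed ball of radius $r$ about the origin. Smooth means $C^\infty$, and homology has integer coefficients. We use freely the semi-algebraic versions of Sard's theorem, curve selection and monotonicity. We also use that first-order statements about real algebraic data are decidable, and that a compact semi-algebraic set can be triangulated effectively, compatibly with finitely many semi-algebraic subsets \cite{BCR,BPR}.

A \emph{cobordism} is a compact smooth manifold $W$ together with a splitting $\partial W=\partial_0W\sqcup\partial_1W$ into closed manifolds. Any of these may be disconnected or empty. It is an \emph{$h$-cobordism} if both inclusions $\partial_iW\to W$ are homotopy equivalences. We call it a \emph{weak product} if $W\setminus\partial_1W$ is diffeomorphic to $\partial_0W\times[0,\infty)$.

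\begin{theorem}\label{thm:stallings}
Every $h$-cobordism of dimension different from $4$ is a weak product.
\end{theorem}

In dimension at least $5$ this is a theorem of Stallings \cite{Stallings}. In dimension at most $3$ every $h$-cobordism is a product, by the classification of curves and surfaces and by the Poincar\'e conjecture. See \cite{HJ} for an account of all cases.

A group $G$ is \emph{superperfect} if $H_1(G)=H_2(G)=0$. The next statement is the Adian--Rabin theorem combined with Novikov's passage to the universal central extension \cite{VKF,CL}.

\begin{theorem}\label{thm:novikov}
There is a computable sequence of finite presentations of superperfect groups $G_k$ such that $G_k$ is trivial if and only if the $k$-th Turing machine halts.
\end{theorem}

An \emph{end collar} of a manifold $Y$ is an open subset homeomorphic to $L\times(0,\infty)$, with $L$ compact, such that the sets $L\times(a,\infty)$ have compact complements and every compact subset of $Y$ misses one of them. We call $L$ its \emph{cross-section}. The following fact is standard.

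\begin{lemma}\label{lem:ends}
Any two end collars of a manifold have homotopy equivalent cross-sections. If $W$ is a cobordism and $W\setminus\partial_1W$ is homeomorphic to $\partial_0W\times[0,\infty)$, then $W$ is an $h$-cobordism.
\end{lemma}

\begin{proof}
Let $U,U'$ be end collars. After shortening $U$ we have $U\subset U'$. Choose shortenings $V'$ of $U'$ and $V$ of $U$ with $V\subset V'\subset U\subset U'$. The inclusions $V\to U$ and $V'\to U'$ are homotopy equivalences. Hence $V'\to U$ has a right and a left homotopy inverse, and it follows that $U\to U'$ is a homotopy equivalence.

In the second assertion, $\partial_0W\to W$ is clearly a homotopy equivalence. For $\partial_1W$, apply the above to $Y=W\setminus\partial_1W$, with $U'=\Int W$ and with $U$ the interior of a collar of $\partial_1W$.
\end{proof}

\subsection{Local triviality}\label{sec:triv}

Let $X$ be a smooth semi-algebraic submanifold, without boundary, of a Euclidean space. Let $f\colon X\to\R^p$ and $\rho\colon X\to[0,\infty)$ be smooth semi-algebraic maps such that $\rho$ is proper on $f^{-1}(\B_1)$. The main case is $X=\R^n$, $p=1$, $\rho(x)=\|x\|^2$.

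Let $\Gamma$ be the set of critical points of $(f,\rho)$. Let $T_\infty$ be the set of limits of $f(x^k)$ over sequences $x^k\in\Gamma$ with $\rho(x^k)\to\infty$. We study the level $0$, and assume that $\eps\in(0,1)$ and $R>0$ satisfy the following condition.
\begin{itemize}
\item[(H)] The ball $\B_\eps$ contains no critical value of $f$ and no nonzero point of $T_\infty$, and $\Gamma\cap F_0\subset\{\rho<R\}$.
\end{itemize}
When $0$ is a regular value, the last requirement holds for all large $R$, by Sard's theorem for $\rho|_{F_0}$. Condition (H) has two consequences:
\begin{align}
&\text{for each } r\ge R \text{ there is } \delta>0 \text{ with } \Gamma\cap\{\|f\|\le\delta,\ R\le\rho\le r\}=\emptyset; \label{eq:near}\\
&\text{for each } \delta>0 \text{ there is } r' \text{ with } \Gamma\cap\{\delta\le\|f\|\le\eps,\ \rho\ge r'\}=\emptyset. \label{eq:far}
\end{align}
Put $L:=F_0\cap\{\rho=R\}$, and call $T_t:=F_t\cap\{\rho\ge R\}$ the \emph{tail} of the fibre $F_t$. Since $\rho$ is a proper submersion on $T_0$, this tail is diffeomorphic to $L\times[0,\infty)$.

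A \emph{connection} on $X_\eps:=f^{-1}(\B_\eps)$ is a smooth family of linear maps $\theta_x\colon\R^p\to T_xX$ with $d_xf\circ\theta_x=\mathrm{id}$. It defines lifts of paths in $\B_\eps$, which exist as long as they stay in a compact set. Connections can be glued by partitions of unity. Hence, for any closed set $A\subset X_\eps$ disjoint from $\Gamma$, some connection \emph{preserves $\rho$} near $A$, in the sense that $d\rho\circ\theta=0$ there. In particular, by \eqref{eq:far}, $f$ is a locally trivial fibration over $\B_\eps\setminus\{0\}$, and also at $0$ if $0\notin T_\infty$.

A \emph{radial lift} is a lift of a segment contained in a radius of $\B_\eps$, in either direction. A \emph{tube} of a connection is a compact set $K\subset X_\eps$ containing every radial lift that meets it. Radial lifts through points of a tube extend over the whole radius. The next lemma is the exhaustion argument of \cite{Palmeira,Meigniez}, in the form we need.

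\begin{lemma}\label{lem:tubes}
If every compact subset of $X_\eps$ lies in a tube of some connection, then $f$ is smoothly trivial over $\B_\eps$.
\end{lemma}

\begin{proof}
Interiors and frontiers are taken in $X_\eps$. Start with any connection $\theta_0$ and its tube $K_0=\emptyset$. Given $\theta_k$ and a tube $K_k$, choose a connection $\theta'$ with a tube $K_{k+1}$ whose interior contains $K_k$ and $X_\eps\cap\{\rho\le k\}$. Let $\chi$ be a smooth function that equals $1$ on $K_k$ and is supported in $\Int K_{k+1}$. Put $\theta_{k+1}:=\chi\theta_k+(1-\chi)\theta'$. Since $\theta_{k+1}=\theta'$ near the frontier of $K_{k+1}$, this set is also a tube of $\theta_{k+1}$.

The connections $\theta_k$ stabilize to a connection $\theta$ that agrees with $\theta_k$ on $K_k$. Each $K_k$ is a tube of $\theta$, so all radial lifts of $\theta$ extend over whole radii. Sending $(x,t)\in F_0\times\B_\eps$ to the endpoint of the lift of $[0,t]$ starting at $x$ gives the trivialization.
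\end{proof}

\begin{lemma}\label{lem:tails}
Assume {\rm (H)}.
\begin{enumerate}
\item[{\rm (i)}] If $f$ is smoothly (respectively, topologically) trivial near $0$, then $T_t$ is diffeomorphic (respectively, homeomorphic) to $L\times[0,\infty)$ for all $t$ near $0$.
\item[{\rm (ii)}] If $T_t$ is diffeomorphic to $L\times[0,\infty)$ for all $t$ near $0$, then $f$ is smoothly trivial near $0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) A trivialization gives maps $h_t\colon F_0\to F_t$ for $\|t\|\le\delta$, with $h_0=\mathrm{id}$. By \eqref{eq:near}, after decreasing $\delta$, some connection preserves $\rho$ on $\{\|f\|\le\delta,\ R\le\rho\le R+1\}$. Its radial lifts give diffeomorphisms
$$\varphi_t\colon F_0\cap\{\rho<R+1\}\to F_t\cap\{\rho<R+1\}$$
that carry $K:=F_0\cap\{\rho\le R\}$ onto $F_t\cap\{\rho\le R\}$.

Fix $t$. The maps $h_{st}^{-1}\circ\varphi_{st}$, $0\le s\le1$, form an isotopy of embeddings into $F_0$ of an open neighbourhood of the compact set $K$, and this isotopy starts at the inclusion. By the isotopy extension theorem (in the topological case, \cite[Corollary~1.2]{EK}), there is a diffeomorphism, respectively a homeomorphism, $g$ of $F_0$ that equals $h_t^{-1}\circ\varphi_t$ on $K$. Then $h_t\circ g\colon F_0\to F_t$ carries $K$ onto $F_t\cap\{\rho\le R\}$. It therefore carries $T_0$ onto $T_t$.

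(ii) We verify the hypothesis of Lemma~\ref{lem:tubes}. Let $C\subset X_\eps$ be compact, and choose $r\ge R$ with $C\subset\{\rho\le r\}$. By \eqref{eq:near} and \eqref{eq:far}, there are a small $\delta\in(0,\eps)$, a large $r'$, and a connection $\theta_0$ preserving $\rho$ near
$$\{\|f\|\le\delta,\ R\le\rho\le r+1\}\ \cup\ \{\delta/2\le\|f\|\le\eps,\ \rho\ge r'\}.$$
We take $\delta$ so small that the tails over the sphere $\|t\|=\delta$ are diffeomorphic to $L\times[0,\infty)$. Put $Y:=\{\|f\|=\delta\}$. Radial lifts identify $\{\delta/2\le\|f\|\le\eps\}$ with $Y\times[\delta/2,\eps]$. Let $C'\subset Y$ be the projection of $C\cap\{\|f\|\ge\delta\}$; it is compact.

\emph{Claim. There is a compactly supported, fibre-preserving isotopy of $Y$ that fixes $\{\rho\le r\}$ pointwise and moves $C'$ into $\{\rho\le r+1\}$.}

Cover the sphere $\|t\|=\delta$ by compact sets $O_1,\dots,O_l$, each lying in an open ball of the sphere. (If $p=1$, these are the two points $\pm\delta$.) Over each such ball, $\theta_0$ gives a trivialization of $Y$ that respects the sets $\{\rho\le s\}$ for $R\le s\le r+1$. Choose $r=r_0<r_1<\dots<r_l=r+1$.

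In a fibre $F_t$ of $Y$, the set $\{\rho\ge r_{i-1}\}$ is obtained from $T_t$ by removing a collar of the boundary, so it is diffeomorphic to $L\times[0,\infty)$. Compressing the second factor, we can move any compact subset of $F_t$ into $\{\rho\le r_i\}$ by a compactly supported isotopy fixing $\{\rho\le r_{i-1}\}$. Perform such an isotopy in all fibres over the $i$-th ball, multiplying its time parameter by a cut-off function that equals $1$ on $O_i$. This moves the part over $O_i$ of any given compact subset of $Y$ into $\{\rho\le r_i\}$. Do this for $i=1,\dots,l$, each time for the current image of $C'$. Later steps fix $\{\rho\le r_i\}$, so the claim follows.

Write the isotopy as $g_\tau$, with $\tau$ decreasing from $\delta$ to $\delta/2$ and $g_\delta=\mathrm{id}$, and make it stationary near both ends. Add to $\theta_0$ the corresponding vertical term, so that the radial lifts in $Y\times[\delta/2,\delta]$ become the curves $\tau\mapsto(g_\tau(y),\tau)$.

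For the new connection, radial lifts still exist across the whole shell $\delta/2\le\|t\|\le\eps$. Over $\B_{\delta/2}$ they preserve the compact set
$$N:=\{\|f\|\le\delta/2,\ \rho\le r+1\}.$$
Hence $N$, together with the outward radial lifts starting in $N\cap\{\|f\|=\delta/2\}$, is a tube. The inward lift from a point of $C$ with $\|f\|\ge\delta$ reaches $N$, by the claim. The inward lift from a point of $C$ with $\|f\|\le\delta$ stays in $\{\rho\le r\}$, so it also reaches $N$. Thus the tube contains $C$.
\end{proof}

\subsection{Tangency cobordisms}

Now let $p=1$, and let $0$ be a regular value of $f$. By Sard's theorem, $(f,\rho)(\Gamma)$ is a semi-algebraic subset of the plane of dimension at most one. It has finitely many branches on which $\rho\to\infty$, so $T_\infty$ is finite (compare \cite[Corollary~2.1]{Pham}).

\begin{lemma}\label{lem:admissible}
For every sufficiently small $\eps>0$, and for all $R$ sufficiently large depending on $\eps$, condition {\rm (H)} holds, $d\rho\ne0$ on $\{|f|\le\eps,\ \rho\ge R\}$, and at each point of $\Gamma$ in this set
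\begin{equation}\label{eq:sign}
0<|f|<\eps\qquad\text{and}\qquad df=\mu\,d\rho\ \text{ with }\ \mu f<0.
\end{equation}
\end{lemma}

\begin{proof}
The sets of critical values of $f$ and of $\rho$ are finite, and so is $T_\infty$. Thus only \eqref{eq:sign} needs proof. If it fails at points with arbitrarily large $\rho$, it fails along a $C^1$ semi-algebraic curve $\gamma(r)$ in $\Gamma\cap\{|f|\le\eps\}$ with $\rho(\gamma(r))=r$. Along this curve $(f\circ\gamma)'=\mu$.

The limit of $f\circ\gamma$ lies in $T_\infty\cap[-\eps,\eps]$, so it is $0$. Hence, for large $r$, we have $|f|<\eps$, and the failure of \eqref{eq:sign} means that $\mu f\ge0$. Then $(f\circ\gamma)^2$ is nondecreasing and tends to $0$, so it vanishes. Therefore $\mu=0$ and $df=0$ along $\gamma$, which contradicts the regularity of $0$.
\end{proof}

\begin{definition}
A pair $(\eps,R)$ with the properties in Lemma~\ref{lem:admissible} is called \emph{admissible}. For such a pair, the \emph{tangency cobordisms} are
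$$W_\pm:=\{\rho=R,\ 0\le\pm f\le\eps\},$$
with $\partial_0W_\pm:=\{\rho=R,\ f=0\}=L$ and $\partial_1W_\pm:=\{\rho=R,\ f=\pm\eps\}$. The tangency cobordisms at a regular value $\lambda$ are those of $f-\lambda$.
\end{definition}

The critical points of $f|_{W_\pm}$ are the points of $\Gamma\cap W_\pm$. They lie on the part of the tangency variety along which $f$ tends to $0$ from above, respectively from below.

\begin{lemma}\label{lem:turn}
For all sufficiently small $t>0$, the tail $T_{\pm t}$ is diffeomorphic to $W_\pm\setminus\partial_1W_\pm$.
\end{lemma}

\begin{proof}
We treat $W_+$; for $W_-$ replace $f$ by $-f$. Let $\Psi:=(f,\rho)$. Consider a segment in $[0,\eps]\times[R,\infty)$ whose direction $(a,b)\ne0$ satisfies $a,b\ge0$. The map $\Psi$ is transverse to it. Indeed, at a point of $\Gamma$ above the segment we have $\mu<0$ by \eqref{eq:sign}, and so
$$b\,df-a\,d\rho=(b\mu-a)\,d\rho\ne0.$$
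If the endpoints are regular values of $\Psi$, the preimage of the segment is therefore a cobordism. By Ehresmann's theorem, its diffeomorphism type does not change in a smooth family of such segments.

Take $t\in(0,\eps)$ so small that $\Gamma$ misses $\{0\le f\le t,\ \rho=R\}$. Take $r'>R$ so large that $\Gamma$ misses $\{t\le f\le\eps,\ \rho\ge r'\}$. Start with the segment from $(0,R)$ to $(\eps,R)$, whose preimage is $W_+$. Move the first endpoint to $(t,R)$. Then move the second endpoint to $(\eps,r')$, and from there to $(t,r')$. The endpoints remain regular values throughout. Thus $W_+$ is diffeomorphic, as a cobordism, to $T_t\cap\{\rho\le r'\}$. The rest of $T_t$ is an open collar attached along $\{\rho=r'\}$, which proves the lemma.
\end{proof}

\section{Main results}\label{sec:3}

\subsection{Characterization of bifurcation values}

Critical values always belong to $B(f)$, so only regular values need to be examined.

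\begin{theorem}\label{thm:real}
Let $f\colon\R^n\to\R$ be a polynomial, $n\ge2$, and let $\lambda$ be a regular value. Let $W_\pm$ be the tangency cobordisms at $\lambda$, for $\rho=\|x\|^2$ and any admissible pair. Consider the following conditions.
\begin{enumerate}
\item[{\rm (i)}] $\lambda\notin B(f)$.
\item[{\rm (ii)}] $W_+$ and $W_-$ are weak products.
\item[{\rm (iii)}] $f$ is topologically trivial near $\lambda$.
\item[{\rm (iv)}] $W_+$ and $W_-$ are $h$-cobordisms.
\end{enumerate}
Then {\rm (i)} $\Leftrightarrow$ {\rm (ii)} $\Rightarrow$ {\rm (iii)} $\Rightarrow$ {\rm (iv)}. If $n\ne5$, all four conditions are equivalent.

The same holds for every triple $(X,f,\rho)$ as in Subsection~\ref{sec:triv}, with $p=1$, $\lambda=0$ and $n=\dim X$.
\end{theorem}

\begin{proof}
We may assume $\lambda=0$. Lemmas~\ref{lem:tails} and~\ref{lem:turn} give (i) $\Leftrightarrow$ (ii), and (i) $\Rightarrow$ (iii) is clear. If (iii) holds, the same two lemmas show that $W_\pm\setminus\partial_1W_\pm$ is homeomorphic to $\partial_0W_\pm\times[0,\infty)$. Lemma~\ref{lem:ends} then gives (iv). Finally, $\dim W_\pm=n-1$, so for $n\ne5$ Theorem~\ref{thm:stallings} gives (iv) $\Rightarrow$ (ii).
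\end{proof}

\begin{remark}
The last assertion covers constrained problems whose feasible set $X$ is defined by polynomial equations satisfying the linear independence constraint qualification.
\end{remark}

\begin{theorem}\label{thm:complex}
Let $f\colon\C^n\to\C$ be a polynomial, $n\ge2$, and let $\lambda$ be a regular value. Choose successively $R$ large, $t\ne\lambda$ close to $\lambda$, and $r'$ large. Put
$$W:=f^{-1}(t)\cap\{R\le\|x\|^2\le r'\},\qquad \partial_0W:=W\cap\{\|x\|^2=R\}.$$
Then $f$ is smoothly trivial near $\lambda$ if and only if $W$ is a weak product. If $n\ne3$, this is also equivalent to the topological triviality of $f$ near $\lambda$, and to $W$ being an $h$-cobordism.
\end{theorem}

\begin{proof}
Assume $\lambda=0$, and take $p=2$ and $\rho=\|x\|^2$. We first recall why $T_\infty$ is finite. A point $c\in T_\infty$ is the limit of $f$ along a semi-algebraic curve $x(r)\in\Gamma$ with $\|x(r)\|=r$. On this curve $d_xf=\kappa\langle\cdot,x\rangle$ for the Hermitian product and some $\kappa\in\C$. Since $\operatorname{Re}\langle x',x\rangle=r$, we get
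$$|(f\circ x)'|\ge|\kappa|\,r=\|d_xf\|.$$
The semi-algebraic function $f\circ x$ converges, so $r\,(f\circ x)'\to0$. Hence $\|x\|\,\|d_xf\|\to0$, that is, $c$ is an asymptotic critical value. There are finitely many of these \cite{KOS,JK}.

Thus (H) holds for small $\eps$ and large $R$. By \eqref{eq:near}, \eqref{eq:far} and Ehresmann's theorem, the tails over a small punctured disc are diffeomorphic to one another, hence to $W\setminus\partial_1W$, and $\partial_0W$ is diffeomorphic to $L$. Now argue as in Theorem~\ref{thm:real}, using $\dim W=2n-2$.
\end{proof}

\subsection{Computability in at most four variables}

\begin{theorem}\label{thm:low}
Let $2\le n\le4$. A regular value $\lambda$ of a polynomial $f\colon\R^n\to\R$ is typical if and only if every connected component $W$ of $W_+$ and of $W_-$ has the following properties:
\begin{enumerate}
\item[{\rm (a)}] $\partial_0W$ and $\partial_1W$ are nonempty and connected;
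\item[{\rm (b)}] if $n=4$, the map $\pi_1(\partial_0W)\to\pi_1(W)$ is an isomorphism.
\end{enumerate}
There is an algorithm that computes $B(f)$ for every such $f$ with real algebraic coefficients.
\end{theorem}

For $n\le3$ this is a form of the known criteria \cite{TZ,CP,IN}.

\begin{proof}
An $h$-cobordism satisfies (a) and (b), so these conditions are necessary by Theorem~\ref{thm:real}. Conversely, assume that they hold. Recall that $W$ lies in a sphere of dimension $n-1$. If $n\le3$, then (a) makes $W$ an arc or an annulus, hence a product.

Let $n=4$. If $\partial_0W$ is a sphere, then $W$ is simply connected by (b). So $\partial_1W$ is a sphere too, and $W$ is a product by Alexander's theorem. Otherwise we apply Stallings' product theorem \cite[Theorem~10.2]{Hempel}. It says that (b) makes $W$ a product $\partial_0W\times[0,1]$, up to punctures and homotopy sphere summands. Neither can occur, because $W$ has exactly two boundary components and lies in the $3$-sphere. In all cases Theorem~\ref{thm:real} shows that $\lambda$ is typical.

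We turn to the algorithm. The finite sets $K_0(f)$ and $T_\infty(f)$ are first-order definable, so they can be computed. For each regular value $\lambda\in T_\infty(f)$, search for an admissible pair of rational numbers; admissibility is a first-order condition. Triangulate $W_\pm$ compatibly with the boundary, and check (a).

To check (b), compute presentations of the two groups and the induced homomorphism $\phi$. The membership problem for finitely generated subgroups of $3$-manifold groups is uniformly solvable \cite{FW}, so we can decide whether $\phi$ is onto. If it is, find preimages of the generators of $\pi_1(W)$ by enumeration. Then $\phi$ is an isomorphism if and only if these preimages define a homomorphism $\psi$ with $\psi\circ\phi=\mathrm{id}$. This amounts to finitely many instances of the word problem in a surface group, which is solvable.
\end{proof}

\subsection{Undecidability in six or more variables}

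Fix $n\ge6$ and put $m:=n-1$. We first encode a group in a pair of hypersurfaces. We then make this pair algebraic, and finally realize it at infinity.

\begin{lemma}\label{lem:model}
Let $G$ be a finitely presented superperfect group. There are a closed, connected, simply connected smooth hypersurface $M\subset\R^m$ and a closed connected smooth hypersurface $Z\subset M\times\R$, separating the two ends, such that
$$\pi_1(Z)\cong G\qquad\text{and}\qquad H_*(M\times\R,Z)=0.$$
\end{lemma}

\begin{proof}
Let $K$ be a finite connected simplicial $2$-complex with $\pi_1(K)\cong G$. Then $H_1(K)=0$, and $H_2(K)$ is free, of rank $b$ say. Let $Y$ be a wedge of $b$ two-spheres.

Hopf's exact sequence $\pi_2(K)\to H_2(K)\to H_2(G)=0$ gives a map $\alpha\colon Y\to K$ that is an isomorphism on homology. There is also such a map $\beta\colon K\to Y$. Indeed, an isomorphism $H_2(K)\to\mathbb Z^b$ is induced by a map from $K$ to $K(\mathbb Z^b,2)=(\C P^\infty)^b$, and we may deform this map into the $2$-skeleton, which is $Y$.

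Since $m\ge5$, every map from a $2$-complex to an open subset of $\R^m$ is homotopic to a piecewise linear embedding. We use this three times, taking smooth regular neighbourhoods \cite{Hirsch}.
\begin{itemize}
\item Embed $Y$ in $\R^m$, with neighbourhood $N_1$.
\item Embed $K$ in $\Int N_1$ in the class of $\beta$, with neighbourhood $N\subset\Int N_1$.
\item Embed $Y$ in $\Int N$ in the class of $\alpha$, with neighbourhood $N_0\subset\Int N$.
\end{itemize}
The inclusions $N_0\subset N\subset N_1$ are isomorphisms on homology.

Removing a subpolyhedron of codimension at least $3$ changes neither connectedness nor the fundamental group. Hence $\partial N_0$, $\partial N_1$ and $C:=N_1\setminus\Int N_0$ are connected and simply connected, while $Z:=\partial N$ is connected with $\pi_1(Z)\cong G$. By excision $H_*(C,\partial N_0)=0$, and by duality $H_*(C,\partial N_1)=0$. So $C$ is an $h$-cobordism of dimension $m\ge5$. By Theorem~\ref{thm:stallings}, its interior is diffeomorphic to $M\times\R$, where $M:=\partial N_0$.

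The hypersurface $Z$ separates the ends of $\Int C$. It cuts $C$ into $C':=N\setminus\Int N_0$ and $C'':=N_1\setminus\Int N$. Excision gives $H_*(C'',Z)=0$ and $H_*(C',\partial N_0)=0$, and duality then gives $H_*(C',Z)=0$. Therefore $H_*(C,Z)=0$.
\end{proof}

\begin{lemma}\label{lem:algebraic}
From a finite presentation of a superperfect group $G$ one can compute polynomials with rational coefficients
$$q(u)\quad\text{and}\quad\Phi(u,v)=v^d+\sum_{j=1}^da_j(u)v^{d-j},\qquad u\in\R^m,\ v\in\R,$$
with $d$ odd, that have the following properties.
\begin{enumerate}
\item[{\rm (a)}] $q$ is coercive, and $0$ is a regular value of $q$. Put $M:=\{q=0\}$.
\item[{\rm (b)}] $0$ is a regular value of $\Phi|_{M\times\R}$. Put $Z:=\{\Phi=0\}\cap(M\times\R)$.
\item[{\rm (c)}] $M$ and $Z$ are nonempty and connected, $\pi_1(M)=1$, $\pi_1(Z)\cong G$, and $H_*(M\times\R,Z)=0$.
\end{enumerate}
\end{lemma}

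\begin{proof}
We first show that such polynomials exist. Take $M$ and $Z$ from Lemma~\ref{lem:model}. We may assume that $M$ lies in the open unit ball. It is the regular zero set of a smooth function that is positive outside $M$. Approximate this function in the $C^1$ norm on $\B_3$ by a rational polynomial, and add $(\|u\|^2/4)^D$ with $D$ large. The added term is $C^1$-small on $\B_1$, is positive on $\B_3\setminus\B_1$, and dominates outside $\B_3$. We obtain a polynomial $q$ satisfying (a), whose zero set is diffeomorphic to $M$. We identify the two.

Similarly, assume $Z\subset M\times(-1,1)$. Choose a smooth function with regular zero set $Z$ that is negative near the lower end and positive near the upper end. Approximate it in the $C^1$ norm on $M\times[-3,3]$ by a rational polynomial, add $(v/2)^d$ with $d$ large and odd, and multiply by $2^d$. This gives $\Phi$, with a regular zero set isotopic to $Z$.

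To find $q$ and $\Phi$, examine all candidates in parallel. Conditions (a) and (b) are first-order. Given these, $M$ and $Z$ are compact, and triangulations yield their components, the relative homology, and presentations of their fundamental groups. If two finite presentations define isomorphic groups, this is eventually confirmed by enumerating Tietze transformations. Hence the search terminates.
\end{proof}

For $V$ so large that $Z\subset M\times(-V,V)$, put
$$E_\pm:=\{(u,v)\in M\times[-V,V]\mid\pm\Phi(u,v)\ge0\}.$$
This is a cobordism from $Z$ to $M\times\{\pm V\}$, and its diffeomorphism type does not depend on $V$.

\begin{lemma}\label{lem:realize}
From $q$ and $\Phi$ as above one can compute a polynomial $f\colon\R^n\to\R$ with rational coefficients, bounded from below and having $0$ as a regular value, with the following property. For a suitable triple $(X,f,\rho)$, where $X\subset\R^n$ is open and contains $f^{-1}([-1,1])$, and a suitable admissible pair, the tangency cobordism $W_\pm$ is diffeomorphic to two disjoint copies of $E_\pm$.
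\end{lemma}

\begin{proof}
\emph{Step 1: a polynomial on a half-space.}
Let $A(u):=(1+\|u\|^2)^e$, where $e:=(d+1)\max\{1,\deg a_1,\dots,\deg a_d\}$. For $c>0$ put
$$H(u,\sigma):=q(u)^d+\sum_{j=1}^da_j(u)\,q(u)^{d-j}\sigma^j+c\,\sigma^{d+1}A(u).$$
For $\sigma>0$ this equals $\sigma^d\Phi(u,q(u)/\sigma)+c\,\sigma^{d+1}A(u)$. The function $-\Phi(u,q(u)/\sigma)/(\sigma A(u))$ on $\{\sigma>0\}$ has finitely many critical values, and we compute a rational $c>0$ different from all of them. Then $0$ is a regular value of $H$ on $\{\sigma>0\}$.

We claim that $H$ is coercive on $\{\sigma\ge0\}$. Put $z_j:=|a_j|^{1/j}\sigma$. By Young's inequality,
$$|a_jq^{d-j}\sigma^j|\le\frac{|q|^d}{2d}+C_1z_j^d.$$
Moreover $z_j^{d+1}\le C_2\sigma^{d+1}A$, and for every $\kappa>0$ the difference $z^d-\kappa z^{d+1}$ is bounded above for $z\ge0$. Therefore
$$H\ \ge\ q^d-\tfrac12|q|^d+\tfrac c2\,\sigma^{d+1}A-C_3,$$
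where $C_1,C_2,C_3$ are constants. Since $q$ is coercive, the claim follows. In particular, we can compute $u_0\in\Q^m$ with $H(u_0,\sigma)>2$ for all $\sigma\ge0$.

\emph{Step 2: sending the boundary of the half-space to infinity.}
For $(x,y)\in\R^m\times\R=\R^n$ define
\begin{equation}\label{eq:f}
f(x,y):=H\big(u_0+yx,\ \|x\|^2\big).
\end{equation}
This polynomial is bounded from below, and $f>2$ when $x=0$ or $y=0$. The map $(x,y)\mapsto(u_0+yx,\|x\|^2)$ takes each of the sets $\{x\ne0,\ \pm y>0\}$ diffeomorphically onto $(\R^m\setminus\{u_0\})\times(0,\infty)$. Its inverse is given by $y=\pm\|u-u_0\|/\sqrt\sigma$ and $x=(u-u_0)/y$. Hence, over $(-2,2)$, the function $f$ consists of two copies of $H|_{\{\sigma>0\}}$. In particular, $0$ is a regular value of $f$.

Take $X:=\{x\ne0\}$ and $\rho:=\|x\|^{-2}=1/\sigma$. Since $H$ is coercive, $\rho$ is proper on $f^{-1}([-1,1])$. The cobordism $W_\pm$ consists of two copies of
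$$D_\pm:=\{u\in\R^m\mid0\le\pm H(u,\sigma)\le\eps\},\qquad\sigma=1/R.$$
By Lemma~\ref{lem:admissible}, we may first take $\eps$ as small as we like, and then $\sigma$ as small as we like.

\emph{Step 3: identification of $D_\pm$.}
Choose $\eta\in(0,1)$ such that $q$ has no critical value in $[-\eta,\eta]$. Then $\{|q|\le\eta\}$ is parametrized by a diffeomorphism $u=u(w,\tau)$, where $(w,\tau)\in M\times[-\eta,\eta]$, $q(u(w,\tau))=\tau$ and $u(w,0)=w$. Take $\eps<\eta^d$. Since $H$ is coercive and $H(u,0)=q(u)^d$, for small $\sigma$ we have $|H|>\eps$ wherever $|q|\ge\eta$. So $D_\pm\subset\{|\tau|<\eta\}$.

On the region $V\sigma\le|\tau|\le\eta$, with $V\ge1$, the formula for $H$ gives
\begin{equation}\label{eq:outer}
H=\tau^d\big(1+O(1/V)\big),\qquad\frac{\partial H}{\partial\tau}=\tau^{d-1}\big(d+O(1/V)\big),
\end{equation}
with constants independent of $\sigma$. Fix $V$ large. As $d$ is odd, on this region $H$ has the sign of $\tau$ and is strictly increasing in $\tau$.

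On the remaining region write $\tau=\sigma v$ with $|v|\le V$. There
$$\sigma^{-d}H=\Phi\big(u(w,\sigma v),v\big)+c\,\sigma A\big(u(w,\sigma v)\big).$$
As $\sigma\to0$, the right side converges to $\Phi(w,v)$ in the $C^1$ norm on $M\times[-V,V]$. The limit has the regular value $0$ and does not vanish on the boundary. Hence, for small $\sigma$, we have $|H|<\eps$ on this region, and $\{|v|\le V,\ \pm H\ge0\}$ is diffeomorphic to $E_\pm$. By \eqref{eq:outer}, the rest of $D_\pm$ is a collar attached along $\{v=\pm V\}$. Thus $D_\pm$ is diffeomorphic to $E_\pm$ as a cobordism.
\end{proof}

\begin{theorem}\label{thm:high}
Fix $n\ge6$. There is a computable sequence of polynomials $f_k\in\Q[x_1,\dots,x_n]$ with the following properties. Each $f_k$ is bounded from below, has $0$ as a regular value, and has fibres with isomorphic homology groups at all levels near $0$. Moreover:
\begin{enumerate}
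\item[{\rm (i)}] If the $k$-th Turing machine halts, then $0\notin B(f_k)$. In particular, the sublevel sets $\{f_k\le t\}$ with $t$ near $0$ are all diffeomorphic.
\item[{\rm (ii)}] If it does not halt, then $0\in B(f_k)$. For all small $t\ne0$, the fibre $f_k^{-1}(t)$ is not homeomorphic to $f_k^{-1}(0)$, and $\{f_k\le t\}$ is not homeomorphic to $\{f_k\le0\}$.
\end{enumerate}
\end{theorem}

\begin{proof}
Apply Lemmas~\ref{lem:algebraic} and~\ref{lem:realize} to the group $G_k$ of Theorem~\ref{thm:novikov}, and call the resulting polynomial $f_k$. We have $E_+\cup E_-=M\times[-V,V]$ and $E_+\cap E_-=Z$. Hence
$$H_*(E_+,Z)\oplus H_*(E_-,Z)\cong H_*(M\times\R,Z)=0.$$
In particular, $E_\pm$ is connected. By Lemma~\ref{lem:turn}, $H_*(T_t,\partial T_t)=0$ for small $t$. So $F_t$ has the homology of $F_t\cap\{\rho\le R\}$, and by \eqref{eq:near} the latter manifolds are all diffeomorphic for $t$ near $0$.

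(i) Here $G_k=1$, so $Z$ is simply connected. Van Kampen's theorem gives
$$\pi_1(E_+)*\pi_1(E_-)\cong\pi_1(M)=1,$$
so $E_\pm$ is simply connected. By duality, $E_\pm$ is acyclic relative to its other boundary component as well. Whitehead's theorem shows that $E_+$ and $E_-$ are $h$-cobordisms. Since $n\ge6$, Theorem~\ref{thm:real} gives $0\notin B(f_k)$.

(ii) Here $G_k\ne1$. The fibre $F_0$ has an end collar with cross-section $\partial_0W_\pm\cong Z\sqcup Z$. By Lemma~\ref{lem:turn}, for small $t\ne0$ the fibre $F_t$ has an end collar with cross-section $\partial_1W_\pm\cong M\sqcup M$. As $\pi_1(Z)\ne1=\pi_1(M)$, Lemma~\ref{lem:ends} shows that $F_t$ and $F_0$ are not homeomorphic. These fibres are the boundaries of the manifolds $\{f_k\le t\}$ and $\{f_k\le0\}$, so the latter are not homeomorphic either.
\end{proof}

\begin{corollary}\label{cor:complete}
For each $n\ge6$, the set of polynomials $f\in\Q[x_1,\dots,x_n]$ with $0\notin B(f)$ is recursively enumerable and many-one equivalent to the halting problem. In particular, no algorithm computes $B(f)$.
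\end{corollary}

\begin{proof}
Theorem~\ref{thm:high} reduces the halting problem to this set. Conversely, given $f$, check that $0$ is a regular value, find an admissible pair, and triangulate $W_\pm$. By simplicial approximation, if an inclusion of finite complexes is a homotopy equivalence, this is eventually confirmed by enumerating simplicial maps and homotopies on subdivisions. So condition (iv) of Theorem~\ref{thm:real} is semi-decidable.
\end{proof}

\begin{remark}
Tangency values and asymptotic critical values are defined by first-order formulas that can be written down from $n$ and $\deg f$. By Corollary~\ref{cor:complete} and Tarski's theorem, no refinement of these notions that keeps this feature can describe $B(f)$ exactly when $n\ge6$.
\end{remark}

\begin{remark}
For $n=5$ the cobordisms $W_\pm$ are four-dimensional. The equivalence (i) $\Leftrightarrow$ (ii) in Theorem~\ref{thm:real} still holds, but Theorem~\ref{thm:stallings} and the general position argument of Lemma~\ref{lem:model} are not available. We do not know whether $B(f)$ is computable in this case.
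\end{remark}

\section{Examples}\label{sec:4}

In the first two examples $n=2$, and the tangency cobordisms lie on a circle of large radius $r$.

\begin{example}
The polynomial $f(x,y)=(xy-1)^2+y^2$ has the unattained infimum $0$, which is a tangency value at infinity \cite[Example~4.3]{Pham}. Here $W_-$ is empty, and $W_+$ consists of two arcs near $(\pm r,0)$ with all four endpoints on the level $\eps$. Thus $\partial_0W_+=\emptyset$ and $0\in B(f)$. With the variables interchanged, $f$ has the form \eqref{eq:f}, with $H(u,\sigma)=u^2+\sigma$ and $u_0=-1$. This example is the model for Step~2 of Lemma~\ref{lem:realize}.
\end{example}

\begin{example}
Following \cite{TZ}, let $f(x,y)=y(2x^2y^2-9xy+12)$. The second factor is at least $15/8$. So $F_0=\{y=0\}$, the value $0$ is regular, and $W_\pm$ lies near the points $(\pm r,0)$. There we can write
$$f=\frac{g(xy)}{x},\qquad g(u)=2u^3-9u^2+12u,\qquad g'(u)=6(u-1)(u-2).$$
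Near $(r,0)$, the restriction of $f$ to the circle has a local maximum close to $5/r$ and a local minimum close to $4/r$. Hence $0\in T_\infty(f)$. Nevertheless, each of $W_+$ and $W_-$ consists of two arcs joining the two levels, so $0\notin B(f)$. The two branches of the tangency variety cancel each other.
\end{example}

\begin{example}
The binary icosahedral group $\langle a,b\mid(ab)^2=a^3=b^5\rangle$ is superperfect and has order $120$. Applied to it, the proof of Theorem~\ref{thm:high} gives, for each $n\ge6$, a polynomial with a regular bifurcation value near which all fibres have the same homology. The tangency branches cancel in homology, and the bifurcation is detected by the fundamental group at infinity.
\end{example}

\end{document}
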